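\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand\PP{\mathbb P}
\newcommand\R{\mathbb R}
\renewcommand\O{\mathcal O}
\newcommand\Ca{\mathcal C}
\newcommand\E{\mathcal E}
\newcommand\F{\mathcal F}
\newcommand\J{\mathcal J}
\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\one{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\title{The Calabi energy of unstable products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

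\begin{abstract}
  Ross found polarisations on products of curves that admit no K\"ahler
  metric of constant scalar curvature.  We compute the infimum of the
  Calabi functional exactly in every class of his family, together with
  the limiting distribution of scalar curvature along minimising
  sequences.  For any surface with nef canonical class we also determine
  the infimum, up to a bounded error, near each big class on the boundary
  of the ample cone.  Its growth is logarithmic, with coefficients given
  by Wahl's volumes of surface singularities.
\end{abstract}

\maketitle

\section{Introduction}

When a K\"ahler class contains no constant scalar curvature K\"ahler
(cscK) metric, Calabi's variational problem still asks how small the
scalar curvature $S$ can be made.  For an ample class $L$ on a surface $X$
with canonical class $K$, put
$$\Ca(L)=\inf_{\omega\in c_1(L)}\int_X S(\omega)^2\,dV .$$
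The Cauchy--Schwarz inequality gives $\Ca(L)\ge 2(K.L)^2/L^2$, and a cscK
metric gives equality.

The first classes without cscK metrics on manifolds with ample canonical
class were found by Ross \cite{Ro}.  Let $C$ be a curve of genus $g$ and
$X=C\times C$.  Write $f$ for the sum of the two fibre classes, $\delta$
for the diagonal, $\delta'=\delta-f$ and $L_t=tf-\delta'$.  Let $s_C$ be
the infimum of the $t$ for which $L_t$ is ample.  If $C$ is a simple
branched cover of $\PP^1$ of degree $d$ with $2\le d-1<\sqrt g$, then
$s_C=g/(d-1)$, and Ross proved that $(X,L_t)$ is slope unstable when $t$
is close enough to $s_C$.  Shu \cite{Sh} used the diagonal to destabilise
$C\times C$ for every $C$ of genus at least two, and Panov--Ross \cite{PR}
treated any surface containing a negative definite divisor of arithmetic
genus at least two.  In the other direction, $c_1(L_t)$ contains a cscK
metric when $t>s_C+\sqrt{s_C^2-g}$, by Song--Weinkove \cite{SW} and
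Chen--Cheng \cite{CC}; see also \cite{SD}.

Donaldson \cite{Do2} showed that a destabilising test configuration
improves the lower bound for $\Ca(L)$, and conjectured that these bounds
are sharp.  Following work of Xia \cite{X1}, the conjecture and its
version for geodesic rays have recently been established
\cite{H2,LW,Zh}.  This expresses $\Ca(L)$ as a supremum over all
degenerations, which remains to be evaluated.  The evaluations in unstable
classes that we know of rely on continuous symmetry, the closest to ours
being that of Sz\'ekelyhidi for a ruled surface \cite{Sz}.  Ross's
surfaces have finite automorphism group.  Our first result computes
$\Ca(L_t)$ for every ample $L_t$.\vspace{.2cm}

{\bf Theorem \ref{thm:main}. }{\it Let $C$ be a curve of genus $g$ with a
  simple branched cover to $\PP^1$ of degree $d$, where
  $1\le d-1<\sqrt g$.  Put $e=2g-2(d-1)^2$ and $\kappa=4(g-1)(d-1)-e$.
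  There are explicit algebraic numbers $s_C<t_2<t_1$ with the following
  properties.
  \begin{enumerate}
  \item If $t\ge t_1$ then $\Ca(L_t)=2(K.L_t)^2/L_t^2$.  A cscK metric
    exists if and only if $t>t_1$.
  \item If $s_C<t<t_1$ then $(X,L_t)$ is slope unstable and $\Ca(L_t)$ is
    given by the formula \eqref{eq:value}, which is algebraic in $t$ for
    $t\ge t_2$.
  \item If $s_C<t\le t_2$ then, for an explicit constant $c_{g,d}$,
    $$\Ca(L_t)=\frac{\kappa^2}{e}\,\log\frac{t-(d-1)}{t-s_C}+c_{g,d}.$$
  \end{enumerate}}\vspace{.2cm}

In the smallest of Ross's examples, $g=5$ and $d=3$, we have $s_C=5/2$,
$t_2\approx 2.658$, $t_1\approx 2.826$, $\kappa^2/e=450$ and
$c_{5,3}\approx 264.3$.  Along every minimising sequence the distribution
of the scalar curvature converges to an explicit measure, and for $t<t_2$
no test configuration attains Donaldson's bound (Theorem
\ref{thm:value}).  The same analysis applies to Shu's polarisations on
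every $C\times C$.

The logarithm is a general phenomenon.  For a negative definite curve
$\Sigma$, let $\Vol(\Sigma)$ be the sum of Wahl's volumes \cite{Wa} of the
singularities obtained by contracting it.  It vanishes exactly when these
are log canonical.\vspace{.2cm}

{\bf Theorem \ref{thm:boundary}. }{\it Let $X$ be a smooth projective
  surface with $K$ nef, let $L_0$ be nef and big, and let $Z_1,\dots,Z_n$
  be the irreducible curves orthogonal to $L_0$.  For $L$ ample, number
  them so that $L.Z_1\le\dots\le L.Z_n$, and put
  $v_j=\Vol(Z_1\cup\dots\cup Z_j)$, $v_0=0$.  Then, uniformly for ample
  $L$ in a neighbourhood of $L_0$,
  $$\Ca(L)=\sum_{j=1}^n (v_j-v_{j-1})\log\frac1{L.Z_j}+O(1).$$}

Here the curves may be singular and may meet in any way.  On a product of
any two curves of genus at least two, $\Ca$ therefore tends to infinity at
every big class on the boundary of the ample cone (Corollary
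\ref{cor:products}).  That bad singularities cause instability is known
from \cite{PR} and from Odaka's theorem \cite{Od}.  Theorem
\ref{thm:boundary} gives the sharp rate.

The main work is in the upper bounds, which have to control every
degeneration.  In Section \ref{sec:paths} we bound the contribution of a
geodesic ray by an integral of intersection numbers.  In Sections
\ref{sec:products} and \ref{sec:boundary} we maximise this integral using
the Zariski decomposition.  The profiles in Section \ref{sec:products},
with their two regimes, are modelled on those of \cite{Sz}.  Section
\ref{sec:jflow} compares the answer with the J-flow and says what is left
open.\vspace{.1cm}

{\bf Notation } Throughout, $X$ is a smooth complex projective surface
with $K$ nef, and $L$ is an ample class in $N^1(X)_\R$.  We omit pullbacks
from the notation.  We take $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and
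$\Ric\omega\in c_1(X)$, and set $dV=\omega^2/2$ and
$S\,dV=\Ric\omega\wedge\omega$.  The average of $-S$ is then
$$\sigma=2K.L/L^2 .$$
For real $(1,1)$-classes, $A\le A'$ means that $A'-A$ is pseudoeffective.
If $A\ge0$ then $\vol(A)$ is the square of the nef part of its Zariski
decomposition \cite{Bo}.  It increases with $A$, and $\vol(A)\ge A^2$.  A
class of positive square which meets a nef class positively is big.

\section{Convex paths of divisors}\label{sec:paths}

Fix a K\"ahler form $\omega\in c_1(L)$ and write
$\omega_\varphi=\omega+dd^c\varphi$.  For a closed $(1,1)$-form $\eta$ put
\begin{gather*}
  \E_\omega(\varphi)=\frac16\int_X\varphi\,
  (\omega^2+\omega\wedge\omega_\varphi+\omega_\varphi^2),\qquad
  \E^\eta(\varphi)=\frac12\int_X\varphi\,\eta\wedge(\omega+\omega_\varphi),\\
  \N(\varphi)=\frac12\int_X\log\Big(\frac{\omega_\varphi^2}{\omega^2}\Big)
  \omega_\varphi^2-\E^{\Ric\omega}(\varphi).
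\end{gather*}
The Mabuchi functional is $\M=\N-\sigma\E_\omega$, and
$\J=\E^\omega-2\E_\omega$ is a positive multiple of Aubin's functional
$I-J$.  By a \emph{ray} we mean a weak geodesic ray
$(\varphi_\tau)_{\tau\ge0}$ with $\varphi_0=0$, each of whose potentials
has bounded Laplacian.  It satisfies $|\varphi_\tau|\le\Lambda\tau$ for
some $\Lambda$.  We write $u=-\dot\varphi_0$ and denote slopes at infinity
by braces, so that $\N\{\varphi\}=\lim\N(\varphi_\tau)/\tau$ and
$\E_\omega\{\varphi\}=-\int u\,dV$.

For rational $L$, a test configuration is given by increasing filtrations
$(V_{r,j})_{j\in\mathbb Z}$ of the spaces $H^0(rL)$, for $r$ divisible,
with finitely generated Rees algebra.  Put
$n_{r,j}=\dim V_{r,j}/V_{r,j-1}$.  The total weight and the
Duistermaat--Heckman measure are
$$w_r=\sum_j jn_{r,j}=b_0r^3+b_1r^2+\cdots,\qquad
\lim_{r\to\infty} r^{-2}\sum_jn_{r,j}\,\delta_{j/r}.$$
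We use the following known results.

\begin{thm}\label{thm:known}
  \begin{enumerate}
  \item $\Ca(L)$ is the supremum of $-2\N\{\varphi\}-\int u^2dV$ over all
    rays.
  \item Suppose $X$ has no holomorphic vector fields.  If for some
    $\epsilon>0$ every ray satisfies
    $\M\{\varphi\}\ge\epsilon\J\{\varphi\}$, then $c_1(L)$ contains a cscK
    metric.
  \item Given a test configuration and a K\"ahler form $\omega\in c_1(L)$,
    there is a bounded function $u$ which pushes $dV$ forward to the
    Duistermaat--Heckman measure and satisfies $\int Su\,dV\le 2b_1$.
  \end{enumerate}
\end{thm}
\begin{proof}
  (1) The infimum of $\|S+\sigma\|_{L^2}$ is the supremum of
  $-\M\{\varphi\}/\|u\|_{L^2}$ over nonconstant $L^2$ geodesic rays.  Xia
  \cite{X1} proves this with the infimum taken over finite energy
  potentials, and the infimum over smooth metrics is the same
  \cite[\S4]{LW}, \cite{H2,Zh}.  By \cite[Theorem 1.5]{DL} our rays
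  suffice.  Rescaling $\tau$ gives
  $\inf\int(S+\sigma)^2dV=\sup(-2\M\{\varphi\}-\int u^2dV)$.  Now replace
  $\varphi_\tau$ by $\varphi_\tau-\sigma\tau$.

  (2) This is the theorem of Chen--Cheng \cite{CC} in the form
  \cite[Theorem 1.9]{DL}, since $\J$ grows like the $L^1$ distance on
  $\{\E_\omega=0\}$ \cite{Da}.

  (3) Take the ray of the test configuration.  The distribution of $u$ is
  found in \cite{H1}.  By convexity and the slope inequality of \cite{BB},
  $\int(S+\sigma)u\,dV\le\M\{\varphi\}$.  The right hand side is the
  non-Archimedean Mabuchi functional \cite{Li}, which is at most the
  Donaldson--Futaki invariant $2b_1+\sigma b_0$ \cite{BHJ}.  Finally
  $b_0=\int u\,dV$.
\end{proof}

A \emph{model} is a birational morphism $Y\to X$ from a smooth projective
surface, with a simple normal crossing divisor $E=\sum E_i$ on $Y$
containing the exceptional locus.  Let $A_i\ge1$ be the log discrepancy of
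$E_i$ over $X$.  For an effective $\R$-divisor $D$ supported on $E$, let
$B(D)=\sum A_iE_i$, summed over the components of $D$.  Given such
divisors $D_\lambda$ and classes $P_\lambda$ on $Y$, we put
\begin{equation}\label{eq:F}
\begin{split}
  G_\lambda&=\tfrac\lambda2P_\lambda^2-(K+B(D_\lambda)).P_\lambda,\\
  \F(P,D)&=2\int_0^\infty
  \big(G_\lambda-\tfrac\lambda2L^2+K.L\big)\,d\lambda .
\end{split}
\end{equation}

\subsection*{Lower bounds}

\begin{defn}
  A {\bf convex path} is a family $D_\lambda=\sum x_i(\lambda)E_i$,
  defined for $\lambda\ge\lambda_0$ with $\lambda_0\ge0$, such that each
  $x_i$ is continuous, convex and zero for large $\lambda$, and each
  $P_\lambda=L-D_\lambda$ is nef.  We set $P_\lambda=0$ for
  $\lambda<\lambda_0$, write $\F(D)=\F(P,D)$, and let $\nu_D$ be the
  measure on $\R$ with distribution function $P_\lambda^2/2$.
\end{defn}

An exceptional $E_i$ outside the support of $D_\lambda$ has
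$0\le P_\lambda.E_i=-D_\lambda.E_i\le0$.  So along a convex path
\begin{equation}\label{eq:red}
  (K+B(D_\lambda)).P_\lambda=(K_Y+(D_\lambda)_{\rm red}).P_\lambda .
\end{equation}
Let $\nu_\omega$ be the pushforward of $dV$ by $-S$, and let $\dist$ be
the quadratic Wasserstein distance between measures of equal mass.

\begin{prop}\label{prop:lower}
  For every convex path $D$ and every K\"ahler form $\omega\in c_1(L)$,
  $$\int_XS^2dV\ge\F(D)+\dist(\nu_\omega,\nu_D)^2 .$$
\end{prop}
\begin{proof}
  Choose an effective exceptional $\mathbb Q$-divisor $F$ with $L-F$ ample
  on $Y$, and an integer $\Lambda>\lambda_0+1$ with $D_{\Lambda-1}=0$.
  Replace $D_\lambda$ by
  $(1-\epsilon)D_\lambda+\epsilon(1-\lambda/\Lambda)_+F$, so that
  $P_\lambda$ is ample for $\lambda_0\le\lambda<\Lambda$.  The new
  components are orthogonal to the old $P_\lambda$, so $\F$ changes little
  when $\epsilon$ is small.  Next approximate $L$ and $\lambda_0$ by
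  rational data, perturbing $\omega$ smoothly.  Approximate the original
  $x_i$ by rational piecewise linear convex functions with nearly the same
  supports.  Both sides of the inequality converge.  We may thus assume
  that the path is rational and piecewise linear, with $P_\lambda$ ample
  for $\lambda_0\le\lambda<\Lambda$ and equal to $L$ for
  $\lambda\ge\Lambda$.

  Fix a positive integer $N$ and put
  $V_{r,j}=H^0(Y,rL-\lceil rD_{j/Nr}\rceil)$ for $j\ge Nr\lambda_0$, and
  $V_{r,j}=0$ otherwise.  This filtration is multiplicative by convexity.
  It is finitely generated because $P_\lambda$ is semiample at each vertex
  of the path.  By asymptotic Riemann--Roch its Duistermaat--Heckman
  measure is $\nu_D$ dilated by $N$.  With $\lambda=j/Nr\in[\lambda_0,\Lambda]$
  and $\Gamma_j=\lceil rD_\lambda\rceil-rD_\lambda$, Riemann--Roch also
  gives
  $$\dim V_{r,j}\ge\tfrac{r^2}2P_\lambda^2
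  -rP_\lambda.\big(\tfrac12K_Y+\Gamma_j\big)-O(1).$$
  On a linear piece where $x_i>0$ its slope is a nonzero rational number.
  The coefficient of $E_i$ in $\Gamma_j$ then runs modulo $1$ through a
  progression with difference $-x_i'/N$, so its average is
  $\frac12+O(1/N)$.  We now sum $w_r=\sum_{j\ge0}(h^0(rL)-\dim V_{r,j})$.
  The Riemann sum of the leading terms differs from $b_0r^3$ by $O(r^2)$,
  uniformly in $N$.  Using \eqref{eq:red} we get
  $$2b_1\le N\int_0^\infty\big((K+B(D_\lambda)).P_\lambda-K.L\big)\,
  d\lambda+O(1).$$
  Let $u$ be the function in Theorem \ref{thm:known}(3) divided by $N$.
  Its distribution is $\nu_D$, so
  $\int u^2dV=\int_0^\infty\lambda(L^2-P_\lambda^2)\,d\lambda$.  Hence
  \begin{align*}
    \int S^2dV&=\int(S+u)^2dV-2\int Su\,dV-\int u^2dV\\
    &\ge\dist(\nu_\omega,\nu_D)^2+\F(D)-O(1/N),
  \end{align*}
  and we let $N\to\infty$.
\end{proof}

\subsection*{Upper bounds}

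An arbitrary ray gives data of nearly the same kind, through the Legendre
transform of Ross--Witt Nystr\"om \cite{RWN}.  Related formulae for the
slopes of the twisted energy and the entropy are in \cite{Li,X2}.  We give
a direct proof of the form we need.

\begin{prop}\label{prop:upper}
  Fix a ray and a model.  There are numbers $m_\lambda$, nef classes
  $P_\lambda\in H^{1,1}(Y,\R)$ and effective divisors
  $D_\lambda=\sum x_i(\lambda)E_i$, all zero for $\lambda$ below some
  $\lambda_-\in\R$ and equal to $L^2$, $L$ and $0$ for large $\lambda$,
  with the following properties.
  \begin{enumerate}
  \item For $\lambda>\lambda_-$ the $x_i$ are convex, $P_\lambda$
    increases, and $R_\lambda=L-D_\lambda-P_\lambda$ satisfies
    $R_\lambda\ge0$ and $R_\lambda.E_i\ge0$ for all $i$.
  \item $\int_{\{u\le\lambda\}}\omega^2\le m_\lambda\le P_\lambda^2$.
  \item The slopes satisfy
    \begin{gather*}
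      \E_\omega\{\varphi\}=\frac12\int_\R(m_\lambda-\one_{\lambda>0}L^2)\,
      d\lambda,\qquad
      \E^\eta\{\varphi\}=\int_\R(P_\lambda-\one_{\lambda>0}L).\eta\,
      d\lambda,\\
      \N\{\varphi\}\ge\int_\R\big((K+B(D_\lambda)).P_\lambda
      -\one_{\lambda>0}K.L\big)\,d\lambda .
    \end{gather*}
  \end{enumerate}
  In particular $-2\N\{\varphi\}-\int u^2dV\le\F(P,D)$.
\end{prop}
\begin{proof}
  Let $\phi_\tau$ be any subgeodesic ray for a K\"ahler form $\vartheta$,
  with $|\phi_\tau|\le\text{const}\cdot\tau$.  Then
  $\hat\phi_\lambda=\inf_{\tau>0}(\phi_\tau+\lambda\tau)$ is
  $\vartheta$-psh or identically $-\infty$, and by \cite{RWN} and
  \cite[\S3]{DZ},
  \begin{equation}\label{eq:slope}
    \E_\vartheta\{\phi\}=\frac12\int_\R\big(\mass_\vartheta(\hat\phi_\lambda)
    -\one_{\lambda>0}[\vartheta]^2\big)\,d\lambda .
  \end{equation}
  Here $\mass_\vartheta$ is the total non-pluripolar Monge--Amp\`ere mass
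  \cite{BEGZ}, taken to be zero on $-\infty$.  Non-pluripolar masses,
  mixed or not, do not increase when a potential becomes more singular
  \cite{DDL1}.

  Let $\psi_\lambda$ be the pullback of $\hat\varphi_\lambda$ to $Y$.  It
  is concave and increasing in $\lambda$, and zero for
  $\lambda\ge\Lambda$.  Let $\lambda_-\ge-\Lambda$ be the infimum of the
  $\lambda$ with $\psi_\lambda\not\equiv-\infty$.  For
  $\lambda>\lambda_-$, let $m_\lambda$ be the mass of $\psi_\lambda$, let
  $x_i(\lambda)$ be its generic Lelong number along $E_i$, and let
  $P_\lambda$ be the class of the non-pluripolar part of
  $\omega+dd^c\psi_\lambda$.

  A closed positive current with no mass on an irreducible curve meets it
  non-negatively.  This shows that $P_\lambda$ is nef and proves the
  claims about $R_\lambda$.  For $\eta$ K\"ahler, $P_\lambda.\eta$
  increases with $\lambda$, so $P_\lambda$ increases by duality of the nef
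  and pseudoeffective cones.  This proves (1).

  By convexity in $\tau$ we have $\{u\le\lambda\}=\{\psi_\lambda=0\}$.  On
  this set the Monge--Amp\`ere measure of $\psi_\lambda$ is $\omega^2$
  \cite{DT}, which gives the first inequality in (2).  Log-concavity of
  masses \cite{DDL2} gives $(P_\lambda.\eta)^2\ge m_\lambda\eta^2$ for
  $\eta$ K\"ahler.  If $\eta-P_\lambda$ is K\"ahler then
  $\eta^2\ge P_\lambda.\eta$, so $P_\lambda.\eta\ge m_\lambda$.  Letting
  $\eta\to P_\lambda$ gives the second inequality.

  The first formula in (3) is \eqref{eq:slope}.  For a K\"ahler form
  $\eta$ and $\lambda>\lambda_-$,
  \begin{equation}\label{eq:mass}
    \mass_{\omega+\epsilon\eta}(\psi_\lambda)
    =m_\lambda+2\epsilon P_\lambda.\eta+\epsilon^2\eta^2 .
  \end{equation}
  On $X$ we have $\E_{\omega+\epsilon\eta}(\varphi_\tau)
  =\E_\omega(\varphi_\tau)+\epsilon\E^\eta(\varphi_\tau)+O(\epsilon^2\tau)$.
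  Comparing the terms of order $\epsilon$ in \eqref{eq:slope} gives the
  second formula for K\"ahler $\eta$, and so for all $\eta$ by linearity.

  It remains to bound the entropy, the first term of $\N$.  Let $s_i$ be
  the canonical section of $\O(E_i)$, with a metric such that
  $h_i=\log|s_i|^2\le0$.  For $T>0$ put $h_{i,\tau}=\max(h_i,-T\tau)$.
  Since $\omega^2$ vanishes on $Y$ like $\prod|s_i|^{2A_i-2}$ and $E$ has
  normal crossings,
  $\int\exp(-\sum A_ih_{i,\tau})\,\omega^2=O(\tau^2)$ as $\tau\to\infty$.
  By Jensen's inequality the entropy of $\varphi_\tau$ is at least
  $-\frac12\sum A_i\int h_{i,\tau}\,\omega_{\varphi_\tau}^2-O(\log\tau)$.
  Fix $i$ and drop it from $h_i$ and $x_i$.  We shall prove
  \begin{equation}\label{eq:entropy}
    \limsup_{\tau\to\infty}\frac1{2\tau}\int_Yh_\tau\,
    \omega_{\varphi_\tau}^2\le-\int_{\Omega_T}P_\lambda.E_i\,d\lambda,
  \end{equation}
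  where $\Omega_T=\{\lambda\in(\lambda_-,\Lambda):
  Tx(\lambda)\ge\Lambda-\lambda\}$.  Letting $T\to\infty$ then completes
  the proof of (3).

  Write $dd^ch=[E_i]-\gamma$, and choose a K\"ahler form $\eta$ on $Y$
  with $\eta-\gamma$ K\"ahler.  Then $\varphi_\tau+\epsilon h_\tau$ is a
  subgeodesic ray for $\omega+\epsilon\eta$, and
  \begin{equation}\label{eq:difference}
    \E_{\omega+\epsilon\eta}(\varphi_\tau+\epsilon h_\tau)
    -\E_{\omega+\epsilon\eta}(\varphi_\tau)
    =\frac\epsilon2\int_Yh_\tau\,\omega_{\varphi_\tau}^2
    +O(\epsilon^2T\tau).
  \end{equation}
  Its Legendre transform $\Psi_\lambda$ is at most $\psi_\lambda$, so has
  no more mass.  For $\lambda\in\Omega_T$ we can say more.  We have
  $\psi_\lambda\le xh+O(1)$, where $x=x(\lambda)>0$.  At a point where
  $\psi_\lambda$ is finite, choose $\tau$ with
  $\varphi_\tau+\lambda\tau\le\psi_\lambda+1$.  Then
  $$-Tx\tau\le(\lambda-\Lambda)\tau\le\varphi_\tau+\lambda\tau
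  \le xh+O(1),$$
  so $h_\tau\le h+O(1)$ there, with a constant independent of the point.
  Hence $\Psi_\lambda\le\psi_\lambda+\epsilon h+O(1)$, and
  $$\mass_{\omega+\epsilon\eta}(\Psi_\lambda)\le m_\lambda
  +2\epsilon P_\lambda.(\eta-E_i)+\epsilon^2(\eta-E_i)^2 .$$
  By \eqref{eq:slope} and \eqref{eq:mass}, the slope of the left hand side
  of \eqref{eq:difference} is at most
  $-\epsilon\int_{\Omega_T}P_\lambda.E_i\,d\lambda+O(\epsilon^2)$.
  Dividing by $\epsilon$ and letting $\epsilon\to0$ gives
  \eqref{eq:entropy}.

  For the last assertion, the integrand in the bound for $\N\{\varphi\}$
  is non-negative when $\lambda<0$, as $K$ is nef.  By (2),
  $\int u^2dV\ge\int_0^\infty\lambda(L^2-P_\lambda^2)\,d\lambda$.
\end{proof}

\section{The Calabi energy of products of curves}\label{sec:products}

In this section $K$ is ample and $Z\subset X$ is a smooth connected curve
of genus at least two with $Z^2<0$.  We use the model $(X,Z)$, and put
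$$e=-Z^2,\quad \kappa=(K+Z).Z,\quad k=\kappa/e,\quad \ell=L.Z,\quad
Q_x=L-xZ.$$
The class $K+Z$ is ample and $(K+Z)^2>K^2$.  We begin with three
elementary facts.

\begin{lem}\label{lem:elementary}
  \begin{enumerate}
  \item Suppose $0\le A\le A'$ and $A.Z\le A'.Z$, and that $A'$ is the sum
    of a nef class and a non-negative multiple of $Z$.  Then
    $A^2\le A'^2$.
  \item If $pK+qZ$ is big then $p>0$.  If moreover $p\le1$ and
    $\vol(pK+qZ)>K^2$ then $q>0$.
  \item Let $\Theta\ge0$ be a $C^1$ function on $[0,\infty)$ with
    $\Theta(0)=0$.  Let $x$ be a bounded convex function on
    $(\lambda_1,\infty)$ which is zero for large $\lambda$.  Then
    $\int_{\{x>0\}}\Theta'(x(\lambda))\,d\lambda\ge0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The projection $A^\perp=A+(A.Z/e)Z$ takes nef classes to nef classes.
  By the Zariski decomposition it also preserves pseudoeffectivity.

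  (1) If $A'.Z\ge0$ then $A'$ is nef and $A^2\le\vol(A)\le A'^2$.
  Otherwise $(A.Z)^2\ge(A'.Z)^2$.  Since $(A')^\perp$ is nef and
  $0\le A^\perp\le(A')^\perp$, we have $(A^\perp)^2\le((A')^\perp)^2$.
  Now use $A^2=(A^\perp)^2-(A.Z)^2/e$.

  (2) Intersecting with $K^\perp$ gives $p>0$.  If $p\le1$ and $q\le0$
  then $pK+qZ\le K$.

  (3) Where $x>0$ it has a convex decreasing inverse, so
  $\rho=-d\lambda/dx$ is non-negative and non-increasing.  The set
  $\{\rho>s\}$ is an interval from $0$ to some $x_s$, and the integral is
  $\int\Theta'\rho\,dx=\int_0^\infty\Theta(x_s)\,ds$.
\end{proof}

Let $z_1<z_2$ be the positive roots of
$$kz_1^2=4z_1+6,\qquad kz_2^3=6(z_2+1)(z_2+2),$$
and put $\sigma_1=6e/(\ell z_1^2)$ and $c_1=\ell z_1/e$.  Consider the
cubic
\begin{equation}\label{eq:cubic}
\begin{split}
  \Theta_0(x)&=\int_0^x\big((K+Z).Q_s-\tfrac\sigma2Q_s^2\big)\,ds\\
  &=\ell x\Big(1-\frac x{c_1}\Big)^2
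  +(\sigma-\sigma_1)\Big(\frac{\ell x^2}2+\frac{ex^3}6\Big).
\end{split}
\end{equation}
In terms of the slopes of \cite{Ro,RT} we have
$\mu_x(\O_Z,L)-\mu(X,L)=3\Theta_0(x)/(x^2(3\ell+ex))$.  Thus $Z$ slope
destabilises if $\Theta_0(x)<0$ for some $x>0$ with $Q_x$ ample.

For $z_1\le z\le z_2$ define
$$U(z)=\frac{6(kz+z+2)}{z(z^2+6z+6)},\qquad
I(z)=\frac{3k^2z^2(z+2)-12kz(z+1)+6(3z+4)}{z(z^2+6z+6)},$$
and for $z\ge z_2$ define
$$U(z)=\frac k{1+z},\qquad I(z)=I(z_2)+k^2\log\frac{1+z}{1+z_2}.$$
The function $U$ is continuous and strictly decreasing.  It satisfies
$U(z_1)=6/z_1^2$ and $(1+z)U(z)\ge k$.

\begin{lem}\label{lem:matching}
  Write $c=\ell z/e$ and $Q=Q_c$.  The conditions
  \begin{equation}\label{eq:matching}
    z\ge z_1,\qquad Q^2>0,\qquad
    \frac{2(K+Z).Q}{Q^2}=\frac e\ell\,U(z)
  \end{equation}
  have a solution if and only if $\sigma\le\sigma_1$.  It is unique, and
  equals $z_1$ exactly when $\sigma=\sigma_1$.
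\end{lem}
\begin{proof}
  Let $x_0$ be the positive root of $Q_x^2=L^2-2\ell x-ex^2$.  The class
  $Q_{x_0}$ is a nonzero point of the closed positive cone, so
  $(K+Z).Q_{x_0}>Z.Q_{x_0}>\ell$.  Put
  $H(c)=\frac e{2\ell}U(z)Q_c^2-(K+Z).Q_c$.  Then
  $H(c_1)=(\sigma_1-\sigma)L^2/2$.  For $c_1\le c<x_0$, away from
  $z=z_2$,
  $$H'(c)=\frac{e^2}{2\ell^2}U'(z)Q_c^2-e(1+z)U(z)+\kappa<0 .$$
  If $c_1<x_0$ we also have $H(x_0)<0$.  So it is enough to show that
  $\sigma\le\sigma_1$ implies $c_1<x_0$.  In that case \eqref{eq:cubic}
  gives $\Theta_0'\le\ell$ on $[0,c_1]$, whereas
  $\Theta_0'(x_0)=(K+Z).Q_{x_0}>\ell$.
\end{proof}

Suppose that $\sigma\le\sigma_1$.  Let $z$, $c$ and $Q$ be given by the
lemma, and let $\lambda_0=eU(z)/\ell$.  We now construct the function that
describes the limiting scalar curvature.  If $z\le z_2$, put for
$0\le y\le z$
$$\theta(y)=\frac{y(z-y)^2(z-y+\beta y)}{z^3},\qquad
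\beta=\frac{6(z+1)(z+2)-kz^3}{2(z^2+6z+6)}\in[0,1].$$
If $z>z_2$, put $\theta(y)=y(1-y/z_2)_+^3$.  In both cases $\theta\ge0$,
$\theta(0)=\theta(z)=\theta'(z)=0$ and $\theta'(0)=1$.  Let
$v(y)=(k+\theta''(y))/(1+y)$.

The number $\beta$ is chosen so that the quartic $\theta$ has
$\theta''(-1)=-k$.  So for $z\le z_2$ the function $v$ is affine, namely
$$v(y)=U(z)+\frac{6(kz^2-4z-6)}{z^2(z^2+6z+6)}\,(z-y).$$
For $z>z_2$ it is affine on $[0,z_2]$ and equals $k/(1+y)$ afterwards.  It
is convex at $z_2$, because $\theta''$ vanishes there and is positive just
to the left.  So $v$ is always convex, with $v(z)=U(z)$, and it is
strictly decreasing if $z>z_1$.  Direct integration gives
$\int_0^zv^2(1+y)\,dy=I(z)$.

Rescale by putting, for $0\le x\le c$,
$$\Theta(x)=\frac{\ell^2}e\,\theta\Big(\frac{ex}\ell\Big),\qquad
u_*(x)=\frac e\ell\,v\Big(\frac{ex}\ell\Big),\qquad w(x)=\ell+ex,$$
and extend $\Theta$ by zero.  Then $u_*w=\kappa+\Theta''$,
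$\Theta'(0)=\ell$ and $u_*(c)=\lambda_0$.  By \eqref{eq:matching},
\begin{equation}\label{eq:identities}
\begin{split}
  \tfrac12Q_x^2&=\tfrac12Q^2+\int_x^cw,\\
  (K+Z).Q_x&=\tfrac{\lambda_0}2Q^2+\int_x^cu_*w+\Theta'(x).
\end{split}
\end{equation}
Let $\nu$ be the pushforward of $w\,dx$ by $u_*$, plus an atom of mass
$Q^2/2$ at $\lambda_0$.  Taking $x=0$ shows that $\nu$ has mass $L^2/2$
and first moment $K.L$.  Its mean is therefore $\sigma$, and so
$\lambda_0\le\sigma$.

\begin{thm}\label{thm:value}
  Suppose that $\sigma<\sigma_1$ and that $W=\lambda_0Q-K-Z$ is nef.  Then
  \begin{equation}\label{eq:value}
    \Ca(L)=e\,I(z)+\frac{2\big((K+Z).Q\big)^2}{Q^2},
  \end{equation}
  where $z$ and $Q$ are determined by \eqref{eq:matching}.  Every K\"ahler
  form $\omega\in c_1(L)$ satisfies
  $$\dist(\nu_\omega,\nu)^2\le\int_XS^2dV-\Ca(L).$$
  If $L$ is rational and $z>z_2$, then no test configuration gives
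  equality in Donaldson's lower bound.
\end{thm}
\begin{proof}
  The class $Q=(W+K+Z)/\lambda_0$ is ample, hence so is $Q_x$ for
  $0\le x\le c$.  The right hand side of \eqref{eq:value} is
  $\int s^2d\nu(s)$.  Put $\Phi(\lambda)=\int(\lambda-s)_+\,d\nu(s)$.
  Since $\frac\lambda2L^2-K.L=\int(\lambda-s)\,d\nu$,
  \begin{equation}\label{eq:Phi}
    2\int_0^\infty\big(\Phi(\lambda)-\tfrac\lambda2L^2+K.L\big)\,d\lambda
    =\int s^2d\nu .
  \end{equation}

  For the lower bound, let $x(\lambda)$ be the inverse of $u_*$, extended
  by zero for $\lambda\ge u_*(0)$.  Then $D_\lambda=x(\lambda)Z$ is a
  convex path with $\nu_D=\nu$.  By \eqref{eq:identities},
  $G_\lambda=\Phi(\lambda)-\Theta'(x(\lambda))$ for
  $\lambda_0<\lambda<u_*(0)$, and $G_\lambda=\Phi(\lambda)$ otherwise.  As
  $u_*'$ is constant where $\Theta>0$, the integral of
  $\Theta'(x(\lambda))$ is $-\int_0^c\Theta'u_*'\,dx=0$.  So
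  $\F(D)=\int s^2d\nu$, and Proposition \ref{prop:lower} gives
  $$\int_X S^2dV\ge\int s^2d\nu+\dist(\nu_\omega,\nu)^2 .$$

  For the upper bound, take any ray, with the data $P_\lambda$ and
  $D_\lambda=x(\lambda)Z$ of Proposition \ref{prop:upper}.  Write
  $\chi_\lambda=K+B(D_\lambda)$, which is $K+Z$ or $K$.  Let $\lambda_1$
  be the infimum of the $\lambda>0$ with $G_\lambda>0$.  For
  $0<\lambda<\lambda_1$ we have $G_\lambda\le0\le\Phi(\lambda)$.

  If $G_\lambda>0$, the class $\lambda P_\lambda-\chi_\lambda$ has square
  $2\lambda G_\lambda+\chi_\lambda^2>0$ and meets $P_\lambda$ positively,
  so it is big.  From then on it increases with $\lambda$, so it is big
  for all $\lambda>\lambda_1$.  Fix such a $\lambda$ and put
  $\bar\lambda=\max(\lambda,\lambda_0)$, $\bar x=\min(x(\lambda),c)$ and
  $$A=\bar\lambda P_\lambda-\chi_\lambda,\qquad
  A'=\bar\lambda Q_{\bar x}-\chi_\lambda=W+(\bar\lambda-\lambda_0)Q+qZ .$$
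  Here $0\le A\le A'$ and $q\ge0$.  If $x(\lambda)>c$ then $q=0$, so $A'$
  is nef and $A^2\le A'^2$.  Otherwise $A'-A=\bar\lambda R_\lambda$, and
  Lemma \ref{lem:elementary}(1) gives the same conclusion.  Expanding the
  squares and using \eqref{eq:identities},
  $$G_\lambda\le\tfrac{\bar\lambda}2P_\lambda^2-\chi_\lambda.P_\lambda
  \le\tfrac{\bar\lambda}2Q_{\bar x}^2-\chi_\lambda.Q_{\bar x}
  \le\Phi(\bar\lambda)-\one_{x(\lambda)>0}\,\Theta'(x(\lambda)).$$
  Now $\Phi(\bar\lambda)=\Phi(\lambda)$, since $\nu$ is supported in
  $[\lambda_0,\infty)$.  Lemma \ref{lem:elementary}(3) and \eqref{eq:Phi}
  give $\F(P,D)\le\int s^2d\nu$.  With Theorem \ref{thm:known}(1) this
  proves the first two assertions.

  Finally suppose that a test configuration gives equality.  Translate and
  rescale the function $u$ of Theorem \ref{thm:known}(3) optimally, and
  let $\nu'$ be its distribution, which does not depend on $\omega$.  As
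  at the end of the proof of Proposition \ref{prop:lower},
  $\int S^2dV\ge\Ca(L)+\dist(\nu_\omega,\nu')^2$ for all $\omega$.  Taking
  a minimising sequence shows that $\nu'=\nu$.  The absolutely continuous
  part of $\nu'$ has piecewise polynomial density \cite{BHJ}.  But if
  $z>z_2$ then $\nu$ has density $\kappa^2/(es^3)$ on an interval.
\end{proof}

The hypothesis on $W$ holds along the whole segment from $K$ to $K^\perp$.
The class $L=aK+Z$ is ample exactly when $a>e/K.Z$.  For such classes
$L^2=aK.L+\ell$, so
$$\sigma a<2\qquad\text{and}\qquad
\frac2{\sigma\ell}=\frac a{aK.Z-e}+\frac1{aK^2+K.Z}.$$
Thus $\sigma\ell$ increases strictly with $a$, from $0$ to $2K.Z$.  On the
other hand
\begin{equation}\label{eq:threshold}
  \sigma_1\ell=\kappa+\tfrac43e-\tfrac23\sqrt{4e^2+6\kappa e}\in(0,\kappa)
\end{equation}
does not depend on $a$.

\begin{thm}\label{thm:segment}
  Let $L=aK+Z$ be ample.
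  \begin{enumerate}
  \item If $\sigma<\sigma_1$ then $Z$ slope destabilises $(X,L)$, there is
    no cscK metric in $c_1(L)$, and the conclusions of Theorem
    \ref{thm:value} hold.
  \item If $\sigma\ge\sigma_1$ then $\Ca(L)=2(K.L)^2/L^2$, and $c_1(L)$
    contains a cscK metric if and only if $\sigma>\sigma_1$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Suppose $\sigma\le\sigma_1$.  By \eqref{eq:matching} we have
  $W^2=(K+Z)^2>K^2$ and $W.Q=(K+Z).Q>0$.  As $Q$ lies in the positive
  cone, $W$ is big.  Also $W=pK+qZ$ with $p=\lambda_0a-1<1$, so $p,q>0$ by
  Lemma \ref{lem:elementary}(2).  Since $W.Z=e(1+z)U(z)-\kappa\ge0$, the
  class $W$ is nef.  It follows that $Q_x$ is ample for $0\le x\le c$, and
  in particular for $x=c_1$.  If $\sigma<\sigma_1$ then
  $\Theta_0(c_1)<0$.  Moreover $\nu$ is then not a single atom, so
  $\Ca(L)>2(K.L)^2/L^2$.  This proves (1).

  Now suppose $\sigma\ge\sigma_1$.  Take $\epsilon\ge0$ with
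  $2\epsilon\le\sigma-\sigma_1$, so small that $(K-\epsilon L)^2>0$ and
  $(K+Z-\epsilon L)^2>K^2$.  Given a ray, with $x(\lambda)$ and
  $\chi_\lambda$ as in the last proof, put
  $$\sigma'=\sigma-2\epsilon,\qquad \chi'_\lambda=\chi_\lambda-\epsilon L,
  \qquad G'_\lambda=\tfrac{\sigma'}2P_\lambda^2-\chi'_\lambda.P_\lambda .$$
  Proposition \ref{prop:upper} gives
  $\M\{\varphi\}-\epsilon\J\{\varphi\}\ge-\int_\R G'_\lambda\,d\lambda$.
  We claim that $\int_\R G'_\lambda\,d\lambda\le0$.

  We may assume that some $G'_\lambda$ is positive.  Let $\lambda_1$ be
  the infimum of such $\lambda$.  At any such $\lambda$ the class
  $A=\sigma'P_\lambda-\chi'_\lambda$ is big with
  $A^2>(\chi'_\lambda)^2$.  By monotonicity $A$ is big for all
  $\lambda>\lambda_1$, and $\vol(A)>K^2$ as long as $x(\lambda)>0$.  For
  $\lambda>\lambda_1$ write
  $$A'=A+\sigma'R_\lambda=\sigma'Q_{x(\lambda)}-\chi'_\lambda=pK+qZ,\qquad
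  p=(\sigma-\epsilon)a-1<1.$$
  Lemma \ref{lem:elementary}(2) gives $p>0$, and $q>0$ if $x(\lambda)>0$.
  If $x(\lambda)=0$ then $q=\sigma-\epsilon>0$.  So $A^2\le A'^2$ by Lemma
  \ref{lem:elementary}(1).  Expanding, this says
  $$G'_\lambda\le-\one_{x(\lambda)>0}\,\Theta_\epsilon'(x(\lambda)),\qquad
  \Theta_\epsilon(x)=\Theta_0(x)
  -\epsilon\Big(\frac{\ell x^2}2+\frac{ex^3}3\Big).$$
  By \eqref{eq:cubic} we have $\Theta_\epsilon\ge0$ on $[0,\infty)$, and
  Lemma \ref{lem:elementary}(3) proves the claim.

  With $\epsilon=0$ we get $\M\{\varphi\}\ge0$, so
  $-2\N\{\varphi\}-\int u^2dV\le\int(2\sigma u-u^2)\,dV\le\sigma^2L^2/2$.
  This gives the value of $\Ca(L)$.  If $\sigma>\sigma_1$ we can take
  $\epsilon>0$, and Theorem \ref{thm:known}(2) gives a cscK metric.  If
  $\sigma=\sigma_1$ there is none.  Indeed $L$ is then a limit of classes
  as in (1), and in the absence of holomorphic vector fields the cscK
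  classes form an open set \cite{LS}.
\end{proof}

\begin{cor}\label{cor:chow}
  Let $L=aK+Z$ be ample and rational.  If $\sigma>\sigma_1$ then $(X,L)$
  is asymptotically Hilbert and Chow stable.  Otherwise it is neither
  asymptotically Hilbert nor asymptotically Chow semistable.
\end{cor}
\begin{proof}
  Chow stability implies Hilbert stability, and Hilbert semistability
  implies Chow semistability.  So the case $\sigma>\sigma_1$ follows from
  \cite{Do1}, and the case $\sigma<\sigma_1$ from \cite{RT}.

  If $\sigma=\sigma_1$ then $z_1=4/(k-\sigma\ell/e)$ is rational, hence so
  is $c_1$, and $Q_{c_1}$ is ample.  For large divisible $r$, the
  degeneration to the normal cone of $Z$ with parameter $c_1$ has
  $$w_r=\sum_{j=0}^{c_1r-1}(c_1r-j)\big(r\ell+je-\tfrac\kappa2\big)
  =b_0r^3+b_1r^2-c_1\big(\tfrac\kappa4+\tfrac e6\big)r,$$
  with $b_0>0$ and $2b_1+\sigma b_0=\Theta_0(c_1)=0$.  Chow semistability
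  of the embedding by $|rL|$ requires $w_r\ge 2b_0r\,h^0(rL)/L^2$
  \cite{RT}.  But the left hand side minus the right hand side is
  $-r\big(c_1(\frac\kappa4+\frac e6)+2b_0\chi(\O_X)/L^2\big)$, which is
  negative.
\end{proof}

We now return to $X=C\times C$, where $f^2=2$, $f.\delta'=0$,
$\delta'^2=-2g$ and $K=(2g-2)f$.

\begin{thm}\label{thm:main}
  Let $C$ be a curve of genus $g$ with a simple branched cover to $\PP^1$
  of degree $d$, where $1\le m=d-1<\sqrt g$.  Put $e=2g-2m^2$ and
  $\kappa=4(g-1)m-e$.  Let $t_1>s_C=g/m$ be the solution of
  $$\frac{8(g-1)\,t(mt-g)}{t^2-g}
  =\kappa+\tfrac43e-\tfrac23\sqrt{4e^2+6\kappa e}.$$
  There is an algebraic number $t_2\in(s_C,t_1)$ such that the following
  hold.
  \begin{enumerate}
  \item If $t\ge t_1$ then $\Ca(L_t)=2(K.L_t)^2/L_t^2$.  A cscK metric
    exists if and only if $t>t_1$.
  \item If $s_C<t<t_1$ then $(X,L_t)$ is slope unstable and $\Ca(L_t)$ is
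    given by \eqref{eq:value}, which is algebraic in $t$ for $t\ge t_2$.
  \item If $s_C<t\le t_2$ then
    $\Ca(L_t)=\frac{\kappa^2}e\log\frac{t-m}{t-s_C}+c_{g,d}$.
  \end{enumerate}
  The numbers $t_2$ and $c_{g,d}$ are determined by \eqref{eq:z} and
  \eqref{eq:log} below.
\end{thm}
\begin{proof}
  Let $Z$ be the residual curve to the diagonal in $C\times_{\PP^1}C$.
  Near a point $(p,p)$ with $p$ ramified, the fibre product is
  $\xi_1^2=\xi_2^2$ and $Z$ is $\xi_1=-\xi_2$.  At its other points one of
  the two coordinates is unramified.  So $Z$ is smooth.  It is connected
  because the monodromy group, being transitive and generated by
  transpositions, is the symmetric group.  It dominates $C$, so has genus
  at least two.  Its class is $mf-\delta'$ \cite{Ro}, which gives the
  stated $e$ and $\kappa$.  Moreover
  $$L_t=\frac{t-m}{2g-2}K+Z,\qquad \ell=2m(t-s_C),\qquad
  \sigma=\frac{4(g-1)t}{t^2-g}.$$
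  By \eqref{eq:threshold}, $\sigma-\sigma_1$ has the sign of $t-t_1$.
  Theorem \ref{thm:segment} now gives everything except the claims about
  $t_2$.

  Put $\rho=\big((K+Z)^2/L_{s_C}^2\big)^{1/2}$ and
  $$Q_*=K+Z+\rho L_{s_C}=(1+\rho)L_{t_*},\qquad
  t_*=\frac{2g-2+m+\rho s_C}{1+\rho}.$$
  Then $Q_*^2=2(K+Z).Q_*$ and $Q_*.Z=\kappa$.  For $s_C<t<t_*$ take
  $c=(t_*-t)/(t_*-m)$.  Then $Q=L_t-cZ=(1-c)L_{t_*}$ is a positive
  multiple of $Q_*$, so $2(K+Z).Q/Q^2=\kappa/Q.Z$.  The corresponding
  $z=ec/\ell$ satisfies
  \begin{equation}\label{eq:z}
    1+z=\frac{Q.Z}\ell=\frac{(t-m)(t_*-s_C)}{(t-s_C)(t_*-m)},
  \end{equation}
  and decreases from $\infty$ to $0$ as $t$ goes from $s_C$ to $t_*$.
  Define $t_2$ by $z=z_2$.  For $t\le t_2$ this $z$ solves
  \eqref{eq:matching}.  Hence $t_2<t_1$ by Lemma \ref{lem:matching}, and
  \eqref{eq:value} becomes
  \begin{equation}\label{eq:log}
    \Ca(L_t)=eI(z_2)+(K+Z).Q_*
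    +\frac{\kappa^2}e\log\frac{(t-m)(t_2-s_C)}{(t-s_C)(t_2-m)} .
  \end{equation}
  Conversely, suppose the solution of \eqref{eq:matching} has $z\ge z_2$.
  Then $W.Z=0$ and $W^2=(K+Z)^2$, which forces $W=\rho L_{s_C}$.  So $Q$
  is a multiple of $Q_*$, \eqref{eq:z} holds, and $t\le t_2$.  For
  $t_2<t<t_1$ we therefore have $z<z_2$, where $U$ and $I$ are rational
  functions.
\end{proof}

\begin{rmk}
  Let $C$ be any curve of genus $g\ge2$.  Theorem \ref{thm:segment}
  applies to the diagonal, for which $e=\kappa=2g-2$, and to Shu's classes
  $tf+\delta'$ with $t>g$.  Such a class contains a cscK metric if and
  only if
  $$\frac{t(t-g)}{t^2-g}>\frac{7-2\sqrt{10}}{12},$$
  and when the opposite strict inequality holds its Calabi energy is
  \eqref{eq:value} with $k=1$.  For the curves of Theorem \ref{thm:main}
  we have thus computed $\Ca$ on every ample class in the span of $f$ and
  $\delta$.
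\end{rmk}

\section{The boundary of the ample cone}\label{sec:boundary}

We again assume only that $K$ is nef.  Recall that a divisor supported on
a negative definite curve, and meeting each component non-positively, is
effective.  Its support is a union of connected components of the curve.

Let $\Sigma\subset X$ be a reduced negative definite curve, and let $E$ be
its reduced preimage in a log resolution $Y$.  Let $\Delta$ be the
$\mathbb Q$-divisor supported on $E$ such that $K_Y+E+\Delta$ is
orthogonal to every $E_i$.  By the local Zariski decomposition there is a
smallest divisor $\Xi\ge\Delta$ supported on $E$ with all $\Xi.E_i\le0$,
and it satisfies $\Xi.(\Xi-\Delta)=0$.  Wahl's volume is
$$\Vol(\Sigma)=-\Xi^2=(K_Y+E).\Xi .$$
It is independent of $Y$, and vanishes if and only if $\Sigma$ contracts
to log canonical singularities \cite{Wa}.  For the curve $Z$ of Section
\ref{sec:products} it equals $\kappa^2/e$.

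\begin{thm}\label{thm:boundary}
  Let $L_0\in N^1(X)_\R$ be nef and big, and let $Z_1,\dots,Z_n$ be the
  irreducible curves orthogonal to $L_0$.  For $L$ ample, number them so
  that the areas $a_j=L.Z_j$ satisfy $a_1\le\dots\le a_n$.  Put
  $\Sigma_j=Z_1\cup\dots\cup Z_j$, $v_j=\Vol(\Sigma_j)$ and $v_0=0$.
  Then, uniformly for ample $L$ in a neighbourhood of $L_0$,
  $$\Ca(L)=\sum_{j=1}^n(v_j-v_{j-1})\log\frac1{a_j}+O(1).$$
\end{thm}
\begin{proof}
  The curve $\Sigma_n$ is negative definite by the Hodge index theorem.
  There are finitely many numberings, so we fix one.  Take a log
  resolution $Y$ of $\Sigma_n$ which is an isomorphism elsewhere.  Let
  $E^j$ be the reduced preimage of $\Sigma_j$, with associated divisors
  $\Delta_j$ and $\Xi_j$.  We use the model $(Y,E^n)$.

  For a class $A$ on $X$, let $A^{(j)}$ be its projection to the
  orthogonal complement of $Z_1,\dots,Z_j$.  If $A$ is nef then so is
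  $A^{(j)}$, and $A^{(j)}-A$ is an effective divisor supported on
  $\Sigma_j$.  Applying this to $K^{(j-1)}$ shows that $K^{(j)}-K$
  increases with $j$.  We have
  \begin{equation}\label{eq:Delta}
    \Delta_j=(K^{(j)}-K)-B(E^j),
  \end{equation}
  so $\Delta_j\ge\Delta_{j-1}$ along $E^{j-1}$.  The part of $\Xi_j$
  supported on $E^{j-1}$ therefore dominates $\Delta_{j-1}$, and it meets
  each component of $E^{j-1}$ non-positively.  By minimality,
  $$0=\Xi_0\le\Xi_1\le\dots\le\Xi_n .$$
  Put $\chi_j=K^{(j)}-\Xi_j=K+B(E^j)-(\Xi_j-\Delta_j)$.

  We now fix constants.  Let $\tilde Z_i$ be the proper transform of
  $Z_i$.  Choose $C_0>0$ larger than all the numbers $K^{(j)}.Z_i$ and
  $\Xi_j.\tilde Z_i$.  Let $F$ be a small positive multiple of the divisor
  on $\Sigma_n$ that meets each $Z_i$ in $-1$.  Then $F$ is effective with
  support $\Sigma_n$, and $L_0-F$ is ample by Kodaira's lemma and the
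  Nakai criterion.  Choose $\lambda_0>0$ so that $\lambda_0F-\Xi_n$ is
  effective and, for all $j$ and all $L$ near $L_0$,
  $$\lambda_0(L-F)-K^{(j)}\text{ is ample},\qquad
  \lambda_0L^2-2\chi_j.L\ge1,\qquad \lambda_0\ge|\chi_j^2| .$$
  Shrink the neighbourhood so that $\lambda_0a_n<C_0$.  For
  $\lambda\ge\lambda_0$, let $j=j(\lambda)$ be the number of $i$ with
  $\lambda a_i<C_0$, and let $a=a_{j(\lambda)}$, where $a_0=0$.  Then
  $\lambda a<C_0$, each component of $E^j$ has $L$-degree at most $a$, and
  $$\int_{\lambda_0}^\infty a\,d\lambda\le nC_0,\qquad
  \int_{\lambda_0}^\infty\frac{v_{j(\lambda)}}\lambda\,d\lambda
  =\sum_{j=1}^n(v_j-v_{j-1})\log\frac{C_0}{\lambda_0a_j}.$$
  Write $I_\lambda=2G_\lambda-\lambda L^2+2K.L$ for the integrand of $\F$.
  On $[0,\lambda_0]$ it is at most $2K.L$, and it is bounded if
  $P_\lambda=0$ there.  So by Section \ref{sec:paths} it is enough to find
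  a convex path starting at $\lambda_0$ with
  $I_\lambda=v_j/\lambda+O(a)$, and to show that every ray has
  $I_\lambda\le v_j/\lambda+O(a)$ for $\lambda\ge\lambda_0$.  The implied
  constants below do not depend on $L$, on $\lambda$ or on the ray.

  \emph{The path.}  Put
  $$D_\lambda=\sum_{i=1}^n\Big(\frac1\lambda-\frac{a_i}{C_0}\Big)_+
  (\Xi_i-\Xi_{i-1})=\int_\lambda^\infty\Xi_{j(s)}\,\frac{ds}{s^2}.$$
  The first expression shows that the coefficients are convex.  We check
  that $L-D_\lambda$ is nef.  It is the sum of the nef class $L-F$ and the
  effective divisor $F-D_\lambda$, so only components of $E^n$ matter.  An
  exceptional curve either lies in $E^j$ or is disjoint from it, so it
  meets every $\Xi_j$ non-positively.  The number
  $\Xi_{j(s)}.\tilde Z_i$ is non-positive for $s<C_0/a_i$, and at most
  $C_0$ otherwise.  So $D_\lambda.\tilde Z_i\le a_i$, as required.

  Now $D_\lambda=\Xi_j/\lambda+O(a)$, and $D_\lambda$ has the same support
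  as $\Xi_j$, which is a union of connected components of $E^j$.  Hence
  $(K_Y+(D_\lambda)_{\rm red}).\Xi_j=v_j$.  By \eqref{eq:red},
  \begin{align*}
    I_\lambda&=\lambda D_\lambda^2+2(K_Y+(D_\lambda)_{\rm red}).D_\lambda
    -2\lambda L.D_\lambda-2L.(D_\lambda)_{\rm red}\\
    &=-v_j/\lambda+2v_j/\lambda+O(a).
  \end{align*}

  \emph{An arbitrary ray.}  Take the data of Proposition \ref{prop:upper}
  and write $P=P_\lambda$.  A component $E_i$ of $E^j$ outside the support
  of $D_\lambda$ has $P.E_i\le L.E_i\le a$.  Since $P$ is nef, it follows
  that $(K+B(D_\lambda)).P\ge\chi_j.P-O(a)$.  Also $K.L=\chi_j.L+O(a)$, so
  $$I_\lambda\le(\lambda P^2-2\chi_j.P)-(\lambda L^2-2\chi_j.L)+O(a).$$
  If the first bracket is at most $1$ then $I_\lambda\le O(a)$.  Otherwise
  $A=\lambda P-\chi_j$ has $A^2>\lambda+\chi_j^2\ge0$ and $A.P>0$, so $A$
  is big.

  The class $M=\lambda L^{(j)}-K^{(j)}$ on $X$ is nef.  Indeed it is the
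  sum of the ample class $\lambda(L-F)-K^{(j)}$ and an effective divisor
  on $\Sigma_n$, it is orthogonal to $Z_i$ for $i\le j$, and
  $M.Z_i\ge\lambda a_i-C_0\ge0$ for $i>j$.  We have
  $$A\le\lambda L-\chi_j=M+\Xi_j-\lambda(L^{(j)}-L)\le M+\Xi_j,$$
  and the last sum is a Zariski decomposition.  So $A^2\le M^2$.  As
  $L^{(j)}-L=O(a)$ and $\lambda a<C_0$,
  \begin{align*}
    I_\lambda&\le\frac{M^2-(\lambda L-\chi_j)^2}\lambda+O(a)\\
    &=-\frac{\big(\Xi_j-\lambda(L^{(j)}-L)\big)^2}\lambda+O(a)
    =\frac{v_j}\lambda+O(a).\qedhere
  \end{align*}
\end{proof}

\begin{cor}\label{cor:products}
  The function $\Ca$ is bounded near $L_0$ if $\Sigma_n$ contracts to log
  canonical singularities, and tends to infinity at $L_0$ otherwise.  On a
  product of two curves of genus at least two, the second case occurs for
  every nef and big class that is not ample.
\end{cor}
\begin{proof}
  If $v_n=0$ then every $\Xi_j$ vanishes.  Otherwise summation by parts
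  gives $\Ca(L)\ge v_n\log(1/a_n)-O(1)$.

  On a product, $n\ge1$ by the Nakai criterion.  Suppose $\Xi_n=0$.  Then
  $\Delta_n\le0$, so by \eqref{eq:Delta} the coefficients of $K^{(n)}-K$
  lie in $[0,1]$.  Hence $(K+Z_1).Z_1\le K^{(n)}.Z_1=0$.  This is
  impossible, as $Z_1$ dominates one of the factors.
\end{proof}

In particular, for every curve $C$ with $s_C>\sqrt g$ we have
$\Ca(L_t)=v\log\frac1{t-s_C}+O(1)$ as $t$ decreases to $s_C$.  Here $v>0$
is the volume of the union of the curves orthogonal to $L_{s_C}$, and no
branched cover is needed.

\section{Comparison with the J-flow}\label{sec:jflow}

The criterion of Song--Weinkove \cite{SW} for properness of the Mabuchi
functional is that $\sigma L-K$ be ample.  For the classes of Theorem
\ref{thm:main} this says $\sigma\ell>K.Z=\kappa+e$, or equivalently
$t>s_C+\sqrt{s_C^2-g}$.  Ross \cite[\S4]{Ro} asked whether this is exactly
the range in which the Mabuchi functional is bounded below.

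It never is.  By \eqref{eq:threshold} we have $\sigma_1\ell<\kappa$, so
$t_1<s_C+\sqrt{s_C^2-g}$.  A cscK metric minimises the Mabuchi functional,
so it is bounded below for all $t>t_1$.  For $t<t_1$, Theorems
\ref{thm:known}(1) and \ref{thm:main} give a ray of negative slope, so it
is unbounded.  For instance, when $g=5$ and $d=3$ the class $L_3$, on
which Ross observed that both tests are inconclusive, contains a cscK
metric.

\begin{rmk}
  We have not decided whether the Mabuchi functional is bounded below at
  the single value $t=t_1$.  Nor do we have a closed formula for $\Ca$ on
  the whole ample cone of an arbitrary product of curves.  Theorem
  \ref{thm:value} requires a smooth curve $Z$, and requires that no other
  curve meet $W$ negatively.  For singular or interacting curves we obtain
  the asymptotics of Theorem \ref{thm:boundary}.  K\"ahler classes outside
  $N^1(X)_\R$ are not treated.
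\end{rmk}

\end{document}
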